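\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sine}{Sine}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Circular Ensembles from Quantum Graphs]{Circular Ensembles in Chaotic
Quantum Transport: a Proof for Regular Quantum Graphs with $\beta=1,2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

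\begin{abstract}
The random matrix theory of quantum transport assumes that the scattering
matrix of a chaotic cavity, sampled over energy, follows one of Dyson's
circular ensembles. We prove this for quantum graphs of fixed degree whose
vertices do not backscatter, in the symmetry classes $\beta=1,2$. The result
holds for all but a vanishing fraction of large regular graphs, for arbitrary
incommensurate lengths in a fixed range, and for any fixed even number of
channels. The only average is over the wave number. The exact formulae for the
cumulants of the conductance and shot noise thus become theorems about
individual deterministic systems. We also prove that the energy dependence of
the scattering matrix, including the Wigner delay time, is that of Random
Matrix Theory, and that the closed graphs obey the Bohigas--Giannoni--Schmit
conjecture.
\end{abstract}

\maketitle
\tableofcontents

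\section{Introduction}

\subsection{Background}

The statistical theory of transport through ballistic quantum dots rests on one
assumption. If the classical motion is chaotic and the leads are ideal, then as
the energy varies the scattering matrix should be distributed like a matrix
from a circular ensemble. This is the COE ($\beta=1$) if time reversal is a
symmetry and the CUE ($\beta=2$) if it is broken. The assumption goes back to
Bl\"umel and Smilansky~\cite{BS90} and was applied to quantum dots
in~\cite{BM94,JPB94}; see~\cite{Bee97} for a review. It is the scattering
counterpart of the conjecture of Bohigas, Giannoni and Schmit~\cite{BGS84},
according to which the levels of a closed chaotic system have the local
statistics of Random Matrix Theory (RMT).

Once the assumption is granted, a great deal can be computed. Osipov and
Kanzieper~\cite{OK08} expressed the generating function of the conductance for
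$\beta=2$ through Painlev\'e~V. Khoruzhenko, Savin and Sommers~\cite{KSS09}
obtained the moments of the conductance and shot noise from Selberg's integral.
Brouwer, Frahm and Beenakker~\cite{BFB97} found the distribution of the proper
delay times. Mezzadri and Simm~\cite{MS13} derived differential equations and
recurrence relations for the cumulants of all three observables when
$\beta=1,2,4$.

These are results about ensembles. Whether a single deterministic system obeys
them is a different question. Semiclassical sums over correlated trajectories
reproduce the RMT answers order by order in the inverse number of
channels~\cite{RS02,HMBH06,BK12}, but the omitted trajectories are not
controlled.

The standard testing ground is the class of \textit{quantum graphs}, for which
Kottos and Smilansky~\cite{KS97,KS00} observed RMT statistics of both the
spectrum and the scattering matrix. Some graphs, such as Neumann stars, behave
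differently~\cite{BBK01}, and Tanner~\cite{Tan01} conjectured that the decisive
property is fast classical mixing. Gnutzmann and Altland~\cite{GA05} and
Pluha\v{r} and Weidenm\"uller~\cite{PW13} derived universality from
supersymmetric integrals, by saddle point arguments that are not rigorous.

On the rigorous side, Aizenman and Warzel~\cite{AW15} showed in great
generality that a single channel sees the Cauchy law, whatever the level
statistics. Brammall and Winn~\cite{BW16} proved quantum ergodicity for graphs
without backscattering. For adjacency matrices of random regular graphs,
Backhausz and Szegedy~\cite{BS19} proved that the entries of eigenvectors have
a Gaussian empirical law, a local law at fixed degree was obtained
in~\cite{BHY19}, and bulk universality at growing degree in~\cite{BHKY17}.
Recently Bourgade and Huang~\cite{BH26} gave a criterion for universality in
terms of loop equations. We know of no earlier proof of the circular ensemble
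hypothesis with several channels, or of the conjecture of~\cite{BGS84}, for
quantum graphs of bounded degree.

In this article we prove both for typical regular graphs without
backscattering. The proof does not use trajectory sums, supersymmetry or Dyson
Brownian motion. It shows instead that the scattering matrix acquires, in the
limit, the symmetry that defines the circular ensembles.

\subsection{Quantum Graphs and the Landauer--B\"uttiker Theory}
\label{ss:model}

Fix a unitary $d\times d$ matrix $\sigma$ such that
\begin{equation}\label{eq:sigma}
\sigma_{aa}=0\quad\text{and}\quad|\sigma_{ac}|<1\qquad\text{for all }a,c.
\end{equation}
Thus a wave that reaches a vertex is never reflected and is always split. The
equi-transmitting matrices of Harrison, Smilansky and Winn~\cite{HSW07} are
examples. The simplest real symmetric one is $\sigma=C/\sqrt5$, where $C$ is a
symmetric conference matrix of order $6$. It defines self-adjoint vertex
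conditions for the Laplacian.

Take $V$ vertices, each carrying $d$ numbered half-edges, and suppose that
$N=dV$ is even. Join the half-edges by a uniformly random pairing
$b\mapsto Jb$, and write $J$ also for the permutation matrix. The half-edge $b$
has a length $\ell_b\in[1,2]$ and a magnetic phase $A_b$. The total length is
$\cL=\sum_b\ell_b$. We consider two symmetry classes:
\begin{align*}
\beta=1:&\quad \sigma=\sigma^{T}\text{ and }A_b=1;\\
\beta=2:&\quad \text{the }A_b\text{ are independent and uniform on the unit circle.}
\end{align*}
Let $\Sigma_0$ be the direct sum of $V$ copies of $\sigma$. At wave number $k$ put
\begin{equation}\label{eq:U}
D=\diag(e^{ik\ell_b}),\qquad \Sigma=DA\,\Sigma_0\,A^{-1}D,\qquad U=J\Sigma .
\end{equation}
If $x_b$ is the amplitude that enters $b$ at its junction with $Jb$, then
$y=\Sigma x$ gives the amplitudes that return to the junctions. The spectrum
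$\{k_j\}$ of the closed graph is the set of zeros of $\det(1-U)$. Its mean
spacing is $\pi/\cL$.

To open the graph, choose $n$ distinct oriented edges uniformly at random, cut
them at their junctions and attach a lead to each loose end. Let
$O=(b_1,Jb_1,\dots,b_n,Jb_n)$ be the list of the $M=2n$ open half-edges. For
$|z|\le1$ and a given input $x_O$, solve
\begin{equation}\label{eq:wave}
y=\Sigma x,\qquad x_b=z\,y_{Jb}\quad(b\notin O),
\end{equation}
and write $y_O=S_O(z)x_O$. The scattering matrix is $S(k)=S_O(1)$. Values
$|z|<1$ describe absorption.

Divide the leads into groups of $n_1\le n_2$, and let $t$ be the block of
$S(k)$ that connects them. In the usual units the conductance, the shot noise
and the Wigner--Smith matrix are
\[
G=\trace tt^*,\qquad P=\trace\bigl(tt^*(1-tt^*)\bigr),\qquad
Q=-iS(k)^{-1}S'(k).
\]
The Wigner delay time is $M^{-1}\trace Q$.

We call $(J,A,O)$ a \textit{sample}. Once a sample and the lengths are chosen,
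nothing is random. The \textit{distribution} of a function of $k$ means the
limit as $\Lambda\to\infty$ of its law when $k$ is uniform in $[0,\Lambda]$.
The lengths are always rationally independent, so by Weyl's equidistribution
theorem this amounts to taking the $D_b$ independent and uniform on the unit
circle. (All the functions of $D$ that we consider are continuous outside a
null set.)

\section{Main Results and Discussions}

We say that a limit holds \textit{for typical samples} if there are sets of
samples, whose probability tends to $1$ as $V\to\infty$, on which it holds
uniformly, and uniformly over all rationally independent lengths in $[1,2]$.
The matrix $\sigma$, which satisfies~\eqref{eq:sigma}, and the number $M$ are
fixed throughout.

\subsection{Conductance and Shot Noise}

\begin{theorem}\label{th:S}
For typical samples, the distribution of $S(k)$ converges weakly to
$\mathrm{COE}(M)$ if $\beta=1$ and to $\mathrm{CUE}(M)$ if $\beta=2$.
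\end{theorem}

Since $G$ and $P$ are bounded continuous functions of $S$, the known law of the
transmission eigenvalues in the circular ensembles~\cite{Bee97} gives the
following.

\begin{corollary}\label{co:G}
For typical samples, the joint distribution of the transmission eigenvalues
converges to the Jacobi Ensemble
\[
\prod_{j=1}^{n_1}T_j^{\frac\beta2(n_2-n_1+1)-1}\prod_{i<j}|T_i-T_j|^\beta,
\qquad T_j\in[0,1].
\]
Every joint cumulant of $G$ and $P$ converges to its value in this ensemble.
\end{corollary}

\begin{remark}
The limiting cumulants are therefore those determined by the differential
equations and recurrence relations of~\cite{OK08,MS13}. For instance, the mean
conductance tends to $n_1n_2/(M-1+2/\beta)$, which contains the weak
localization correction. If we then let $n_1=n_2\to\infty$, the variance tends
to the universal value $1/(8\beta)$.
\end{remark}

\subsection{The Wigner Delay Time}

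Let $\Sine_\beta$ be the limit as $M\to\infty$ of the eigenangles of the
$M\times M$ circular ensemble, multiplied by $M$. It is a simple stationary
point process of intensity $1/2\pi$, and the variance of its counting function
grows logarithmically~\cite{Meh04}. Let $\{\lambda_j\}$ be its points. Let
$\gamma_j$ be independent standard Gaussian vectors, in $\mathbb{R}^M$ if
$\beta=1$ and in $\C^M$ if $\beta=2$. Define
\begin{equation}\label{eq:model}
\bK(w)=\lim_{R\to\infty}\sum_{|\lambda_j|\le R}
\frac{2\gamma_j\gamma_j^*}{\lambda_j-w},\qquad
\bS(w)=\frac{\bK(w)-i}{\bK(w)+i}.
\end{equation}
This is the Hamiltonian model of chaotic scattering~\cite{VWZ85,Bro95}, with
ideal leads, in the limit of infinitely many levels.

\begin{theorem}\label{th:process}
For typical samples, the function $w\mapsto S(k+w/2\cL)$ converges in
distribution to $\bS(w)$, locally uniformly in $\im w>0$ and jointly with its
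value and derivative at $w=0$. In particular, $Q/2\cL$ converges in
distribution to $-i\bS(0)^{-1}\bS'(0)$.
\end{theorem}

The last matrix is the Wigner--Smith matrix of RMT in units of the Heisenberg
time. Its eigenvalues are the subject of~\cite{BFB97}, and the cumulants of its
trace are studied in~\cite{MS13}.

\subsection{The Spectrum of the Closed Graph}

\begin{theorem}\label{th:BGS}
For typical samples, the point process $\{2\cL(k_j-k)\}$ converges in
distribution to $\Sine_\beta$.
\end{theorem}

\begin{remark}
A uniform pairing gives a simple graph with probability bounded away from
zero~\cite{Bol01}. Hence the three theorems also hold for all but a vanishing
fraction of simple $d$-regular graphs, with the edges at each vertex numbered
at random.
\end{remark}

The proof has three steps.

In Sec.~\ref{se:abs} we show that $S_O(z)$ is small as soon as the absorption
is large compared with the level spacing. This is a weak local law. As
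in~\cite{BHY19}, it comes from resampling the graph near an edge and from a
continuity argument. The unitary setting makes it short, because all the
variables are bounded.

In Sec.~\ref{se:gauss} we show that the values of finitely many eigenvectors at
a random edge are jointly Gaussian. Here we adapt the strategy of Backhausz and
Szegedy~\cite{BS19}, in which a counting argument is played against an entropy
inequality proved by heat flow.

The third step, in Sec.~\ref{se:asym}, turns Gaussian eigenvectors into RMT
statistics. They make the limit of $JS$ invariant under conjugation by a
unitary or orthogonal group. The scattering matrix also has an exact symmetry,
since the phases accumulated on the open half-edges are uniform. Together the
two symmetries generate the whole invariance group of the circular ensemble.
The levels are then recovered from the scattering matrix at a single energy by
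letting $M\to\infty$, an idea that comes from the theory of infinite random
matrices~\cite{OV96,BO01}.

\section{Scattering with Absorption}
\label{se:abs}

In this section and the next, $J$, $A$, $O$ and $D$ are all random. Constants
depend only on $\sigma$ and $n$ unless stated otherwise.

\begin{proposition}\label{pr:local}
Let $n\ge2$, $0\le z<1$ and $m=N(1-z^2)$. Then
$\E\|S_O(z)\|^2\le Cm^{-1/2}$.
\end{proposition}

\subsection{Cutting Additional Edges}

Since $\Sigma$ is unitary, a solution of~\eqref{eq:wave} satisfies
\begin{equation}\label{eq:flux}
\|x_O\|^2-\|y_O\|^2=(1-|z|^2)\sum_{b\notin O}|y_b|^2 .
\end{equation}
Thus $S_O(z)$ is a contraction, holomorphic in $|z|<1$. Let $O'\supset O$ be a
larger union of edges. The same wave solves the problem for $O'$, with the
additional input $zJy_{O'\setminus O}$. Therefore
\begin{equation}\label{eq:cut}
\bigl\|S_{O'}(x_O,0)-(S_Ox_O,0)\bigr\|\le2\|y_{O'\setminus O}\|.
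\end{equation}
Suppose that, given the graph, the phases and $O$, each half-edge lies in
$O'\setminus O$ with probability $O(1/N)$. By~\eqref{eq:flux}, the right-hand
side of~\eqref{eq:cut} is then $O(m^{-1/2})\|x_O\|$ in $L^2$.

Let $r_b$ be the $(b,b)$ entry of $S_{\{b,Jb\}}(z)$, that is, the reflection
amplitude when only one edge is cut. Put
\[
\rho=\rho(z)=\frac1N\sum_b|r_b|^2 .
\]

\begin{lemma}\label{le:diag}
If $O$ consists of $n\ge2$ random edges, then
$S_O=\diag(r_b)_{b\in O}+O(m^{-1/2})$ in $L^2$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:cut}, starting from one of the edges. This treats the diagonal
entries and the entries between different edges. The list $O$ is a uniform
$2n$-tuple of half-edges, the other half-edges are paired uniformly, and $S_O$
does not depend on how $J$ acts on $O$. Hence all off-diagonal entries of $S_O$
have the same law, and the bound also holds between the two ends of one edge.
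\end{proof}

\subsection{A Recurrence Inequality}

\begin{lemma}\label{le:gap}
There is $\delta>0$ such that $\E[\rho\,1_{\rho\le\delta}]\le Cm^{-1/2}$.
\end{lemma}

\begin{proof}
Let $b$ be a uniform half-edge and let $v,v'$ be the ends of its edge. Outside
an event of probability $O(1/N)$, we have $v\ne v'$, and the set $I$ of the
other $2(d-1)$ half-edges at $v,v'$ is joined to half-edges of other vertices.
Delete $v$ and $v'$. What remains is an open graph $\Gamma^-$. It is
distributed like a closed graph $\Gamma'$ on $V-2$ vertices with $d-1$ random
edges cut, and it is independent of the phases at $v,v'$.

Let $\rho'$ be the value of $\rho$ for $\Gamma'$. Let $\rho^-$ be the mean
square reflection amplitude obtained by cutting one more edge of $\Gamma^-$.
Two applications of~\eqref{eq:cut} give
\begin{equation}\label{eq:stable}
\E|\rho-\rho^-|+\E|\rho'-\rho^-|\le Cm^{-1/2}.
\end{equation}

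Let $R$ be $z^2$ times the scattering matrix of $\Gamma^-$, indexed by $I$.
Eliminating $\Gamma^-$ from~\eqref{eq:wave} gives
\[
r_b=\Sigma_{bI}R(1-\Sigma_{II}R)^{-1}\Sigma_{Ib}.
\]
Write $R^{\rm off}$ for the off-diagonal part of $R$. Since $\Sigma$ has zero
diagonal,
\[
\|R\Sigma_{II}R\|\le C\Delta,\qquad
\Delta:=\sum_{c\ne c'}|R_{cc}R_{c'c'}|+\|R^{\rm off}\| .
\]
We claim that
\begin{equation}\label{eq:linear}
\Bigl|r_b-\sum_{c\in I}\Sigma_{bc}\Sigma_{cb}R_{cc}\Bigr|\le C\Delta .
\end{equation}
If $\|R\Sigma_{II}R\|\le\frac12$, then $\|(1-\Sigma_{II}R)^{-1}\|\le4$, and we
use
\[
R(1-\Sigma_{II}R)^{-1}=R+R\Sigma_{II}R(1-\Sigma_{II}R)^{-1}.
\]
Otherwise $\Delta$ is bounded below, while the left-hand side
of~\eqref{eq:linear} is at most $2$.

The terms of the sum in~\eqref{eq:linear} contain the independent uniform
phases $D_c^2$, so they are orthogonal given $\Gamma^-$. Moreover,
by~\eqref{eq:sigma},
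\[
\sum_c|\Sigma_{bc}\Sigma_{cb}|^2\le\theta:=\max_{a,c}|\sigma_{ac}|^2<1 .
\]
Let $\chi\colon[0,1]\to[0,1]$ be Lipschitz. The law of $\Gamma^-$ is symmetric
in its open half-edges, so when we estimate a term with $c\ne c'$ we may assume
that they lie on different edges of $\Gamma'$. Lemma~\ref{le:diag}
and~\eqref{eq:stable} then give
\begin{align*}
\E\bigl[\chi(\rho^-)|R_{cc}|^2\bigr]&\le\E[\chi(\rho)\rho]+C_\chi m^{-1/2},\\
\E\bigl[\chi(\rho^-)\Delta^2\bigr]&\le C\,\E[\chi(\rho)\rho^2]+C_\chi m^{-1/2}.
\end{align*}
Also $\E[\chi(\rho)\rho]=\E[\chi(\rho^-)|r_b|^2]+O(m^{-1/2})$.
Squaring~\eqref{eq:linear}, we obtain
\[
\E[\chi(\rho)\rho]\le\frac{1+\theta}2\,\E[\chi(\rho)\rho]
+C'\,\E[\chi(\rho)\rho^2]+C_\chi m^{-1/2},
\]
with $C'$ independent of $\chi$. Take $\chi=1$ on $[0,\delta]$ and $\chi=0$
beyond $2\delta$, where $2C'\delta<(1-\theta)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:local}]
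By the Schwarz--Pick lemma,
\[
\bigl|\sqrt{\rho(z)}-\sqrt{\rho(z')}\bigr|\le\frac{2|z-z'|}{1-zz'},
\qquad 0\le z,z'<1 .
\]
Join $0$ to $z$ by points $z_j$ whose consecutive hyperbolic distances, except
perhaps the first, equal a small constant. Choose the constant so that
$\rho(z_{j-1})\le\delta/4$ implies $\rho(z_j)\le\delta$. We have $\rho(0)=0$.
If $\rho(z)>\delta$, then $\rho(z_j)\in(\delta/4,\delta]$ for some $j$. By
Lemma~\ref{le:gap}, this has probability at most
\[
C\sum_j\bigl(N(1-z_j^2)\bigr)^{-1/2}\le Cm^{-1/2},
\]
because the terms grow geometrically. Hence $\E\rho\le Cm^{-1/2}$, and
Lemma~\ref{le:diag} completes the proof.
\end{proof}

\section{Entropy and the Gaussian Law of the Eigenvectors}
\label{se:gauss}

\subsection{Approximate Eigenvectors}

Conjugating $U$ by $DA^{-1}$ moves the amplitudes from the junctions to the
vertices. The result is $W\Sigma_0$, where the non-zero entries of $W$ are
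\[
W_{b,Jb}=\vartheta_b\alpha_b,\qquad \vartheta_b=D_bD_{Jb},\qquad
\alpha_b=\bar A_bA_{Jb}.
\]
In order to obtain statements about individual samples we need two independent
copies $D,D'$ on the same graph $(J,A)$. Fix an integer $p$ and let
$\cE=\C^p\oplus\C^p$, regarded as a real Euclidean space. Let $\mathcal U$ be
the orthogonal map of $\cE^N$ that acts as $W\Sigma_0$ on the first $p$
coordinates and as $W'\Sigma_0$ on the others. Accordingly, $\vartheta_b$ now
denotes a pair of phases, one for each summand of $\cE$.

For $x\in\cE^N$ put $y=\Sigma_0x$ and $u_b=(x_b,y_b)\in\cE^2$. Let
$\mathbb T$ be the torus of maps
\[
(x,y)\mapsto(\bar\vartheta\bar\alpha\,x,\ \vartheta\bar\alpha\,y)
\]
of $\cE^2$, where $\vartheta$ is a pair of phases and $\alpha$ is a phase, with
$\alpha=1$ if $\beta=1$. Let $\iota(x,y)=(y,x)$; it normalizes $\mathbb T$. The
equation $\mathcal Ux=x$ says that $u_{Jb}=\iota\tau_bu_b$, where $\tau_b$ is
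the element of $\mathbb T$ given by $(\vartheta_b,\alpha_b)$.

Denote by $\cG$ the set of centred, $\mathbb T$-invariant, possibly degenerate
Gaussian laws on $\cE^2$. Distances between laws refer to a metric for weak
convergence.

\begin{proposition}\label{pr:gauss}
Fix $p$, $C_0$ and $\varepsilon>0$, and let $\varepsilon_N\to0$. With
probability tending to $1$, for every $x\in\cE^N$ such that
\begin{equation}\label{eq:approx}
\|x\|^2\le C_0N,\qquad\|x-\mathcal Ux\|^2\le\varepsilon_NN,
\end{equation}
the empirical law of the $u_b$ is within $\varepsilon$ of $\cG$.
\end{proposition}

Let $x_v\in\cE^d$ be the restriction of $x$ to the vertex $v$. If $b$ is the
$a$-th half-edge at $v$, then $u_b=\pi_ax_v$, where
$\pi_a\xi=(\xi_a,(\sigma\xi)_a)$. By~\eqref{eq:sigma} and unitarity,
\begin{equation}\label{eq:frame}
\pi_a\pi_a^T=1,\qquad\sum_{a=1}^d\pi_a^T\pi_a=2 .
\end{equation}
Let $\mu$ be a law on $\cE^d$ with finite second moment, and put
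$\bar\mu=d^{-1}\sum_a\pi_a\mu$. Let $\mu_t$ be the convolution of $\mu$ with
the centred Gaussian of covariance $t$. Let $f_0$ be the density of
$\overline{\mu_1}$, and let $f$ be its average over the group
$\mathbb T\cup\iota\mathbb T$. With $h$ denoting differential entropy, define
\[
H(\mu)=\frac12h(f)-\frac1d\,h(\mu_1).
\]

\begin{lemma}\label{le:entropy}
If $\bar\mu\notin\cG$, then $H(\mu)>0$.
\end{lemma}

The proof is in Appendix~\ref{ap:entropy}.

The laws on $\cE^d$ with second moment at most $dC_0$ form a compact set. To
prove Proposition~\ref{pr:gauss} it is therefore enough to fix one such $\mu$
with $H:=H(\mu)>0$, and to find a neighbourhood of $\mu$ that, with probability
tending to $1$, contains the empirical law of $(x_v)$ for no $x$
satisfying~\eqref{eq:approx}.

Let $0<z<1$, and let $\varphi$ denote the centred Gaussian density of
covariance $1-z^2$, in any dimension. Let $\mathcal A$ be the set of
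$x\in\cE^N$ for which the empirical law of $(x_v)$ lies in a neighbourhood
$\mathcal N$ of $\mu_1$ and has second moment at most $C_1$. Here $C_1$ is a
large constant depending only on $C_0$, $d$ and $p$. We estimate
\[
Z=\int_{\mathcal A}\varphi\bigl((1-z\mathcal U)x\bigr)\,dx
\]
from above and from below.

\subsection{The Upper Bound}

\begin{lemma}\label{le:match}
Let $\kappa\ge0$ be a bounded, continuous, symmetric kernel on $\cE^2$, let
$\nu$ be a law on $\cE^2$ and let $\eta>0$. If $N$ is large and the empirical
law of the points $u_b$ is close enough to $\nu$, then
\[
\E_J\prod_{\{b,Jb\}}\kappa(u_b,u_{Jb})\le
\Bigl(\iint\kappa\,d\nu\,d\nu+\eta\Bigr)^{N/2}.
\]
\end{lemma}

\begin{proof}
Divide $\cE^2$ into $q$ cells with $\nu$-null boundaries, and replace $\kappa$
by its supremum on each product of cells. For a suitable division this
increases the integral by at most $\eta/2$. Generate $J$ by listing the
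half-edges in random order and joining them two by two. The sequence of cells
visited is distributed like $N$ independent draws from the empirical law,
conditioned on visiting each cell the correct number of times. These are the
most likely counts, so the condition has probability at least $(N+1)^{-q}$.
Removing it costs only a polynomial factor.
\end{proof}

\begin{lemma}\label{le:upper}
For every $z$ close enough to $1$ there is $\mathcal N$ such that
$\E Z\le e^{-3HN/4}$ for large $N$.
\end{lemma}

\begin{proof}
Averaging over the phases of the edges gives
\[
\E\,\varphi\bigl((1-z\mathcal U)x\bigr)=\E_J\prod_{\{b,Jb\}}\kappa_z(u_b,u_{Jb}),
\]
where, for $u=(x,y)$ and $u'=(x',y')$,
\[
\kappa_z(u,u')=\E_{\vartheta,\alpha}\,
\varphi(x-z\vartheta\alpha y')\,\varphi(x'-z\vartheta\bar\alpha y).
\]
Let $\eta>0$ be small, $f_\eta=f+\eta$, and
$\kappa(u,u')=\kappa_z(u,u')/\sqrt{f_\eta(u)f_\eta(u')}$.

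As $z\to1$, the measure $\kappa_z(u,u')du'$ tends to the law of $\iota\tau u$
with $\tau$ uniform in $\mathbb T$. Let $f_1$ be the average of $f_0$ over
$\mathbb T$, so that $f=\frac12(f_1+f_1\circ\iota)$. The function
$f_0/\sqrt{f_\eta}$ is bounded, continuous and integrable. Hence
\[
\lim_{z\to1}\iint\kappa(u,u')f_0(u)f_0(u')\,du\,du'
=\int\frac{f_1(u)f_1(\iota u)}{f_\eta(u)}\,du\le\int f=1 .
\]
By Lemma~\ref{le:match}, for $z$ close to $1$ and then $\mathcal N$ small, we
have uniformly in $x\in\mathcal A$
\begin{equation}\label{eq:cost}
\frac1N\log\E\,\varphi\bigl((1-z\mathcal U)x\bigr)
\le\frac12\int f_0\log f_\eta+2\eta .
\end{equation}
The integral equals $\int f\log f_\eta$, which tends to $-h(f)$ as $\eta\to0$.

It remains to bound the volume of $\mathcal A$. Let $\varrho$ be the mixture,
with weights $1-\eta$ and $\eta$, of the density of $\mu_1$ and a Cauchy
density on $\cE^d$. Then $\log\varrho$ is continuous and has logarithmic
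growth, so its integral is weakly continuous on laws with second moment at most
$C_1$. Also $-\int\log\varrho\,d\mu_1\le h(\mu_1)+2\eta$. For small
$\mathcal N$ it follows that $\prod_v\varrho(x_v)\ge e^{-V(h(\mu_1)+3\eta)}$ on
$\mathcal A$. Thus $\mathcal A$ has volume at most $e^{V(h(\mu_1)+3\eta)}$.
Combine this with~\eqref{eq:cost}, having fixed $\eta$ small compared with $H$.
\end{proof}

\subsection{The Lower Bound}

Fix $z$ as in Lemma~\ref{le:upper} and such that $C_0(1-z)<H/4$. Then fix
$\mathcal N$.

A random regular graph is locally a tree~\cite{Bol01}: with probability tending
to $1$, for each fixed $j$ only $o(V)$ vertices lie on a closed
non-backtracking walk of length $j$. By~\eqref{eq:sigma}, at all other vertices
the diagonal block of $\mathcal U^j$ vanishes. In particular
\begin{equation}\label{eq:tree}
\trace\mathcal U^j=o(N)\quad(j\ge1),\qquad\log\det(1-z\mathcal U)=o(N).
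\end{equation}

Let $Y$ be a standard Gaussian vector in $\cE^N$, and put
\[
\xi=\sqrt{1-z^2}\,(1-z\mathcal U)^{-1}Y .
\]
A change of variables and~\eqref{eq:tree} give
$Z=e^{o(N)}\,\Prob_Y(\xi\in\mathcal A)$. The covariance of $\xi$ is
$\sum_{j\in\mathbb Z}z^{|j|}\mathcal U^j$. Therefore $\xi_v$ has covariance
$1+o(1)$ at all but $o(V)$ vertices.

Suppose that $x$ satisfies~\eqref{eq:approx} and that the empirical law of
$(x_v)$ is close to $\mu$. The average of a bounded Lipschitz function over the
points $x_v+\xi_v$ has a mean close to its integral against $\mu_1$. Its
variance is $O(1/N)$, by the Gaussian Poincar\'e inequality. Hence
$\Prob_Y(x+\xi\in\mathcal A)\ge\frac12$.

Translating $\xi$ by $x$ is the same as translating $Y$ by
$s=(1-z^2)^{-1/2}(1-z\mathcal U)x$. By~\eqref{eq:approx},
$\|s\|^2\le(2C_0(1-z)+o(1))N$. Thus
\[
\Prob_Y(\xi\in\mathcal A)
=\E_Y\bigl[1_{x+\xi\in\mathcal A}\,e^{-\langle Y,s\rangle-\|s\|^2/2}\bigr]
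\ge e^{-(C_0(1-z)+o(1))N}.
\]
It follows that $Z\ge e^{-HN/2}$ for large $N$. By Lemma~\ref{le:upper} and
Markov's inequality, this event has probability tending to $0$.
Proposition~\ref{pr:gauss} is proved. \qed

\subsection{Eigenvectors at the Junctions}

Let $\psi_j$ be orthogonal eigenvectors of $U$, with
\[
U\psi_j=e^{-i\lambda_j/N}\psi_j,\qquad\|\psi_j\|^2=N,\qquad
|\lambda_1|\le|\lambda_2|\le\dots\le\pi N .
\]
We choose them so that the vectors $DA^{-1}\psi_j$ are measurable functions of
$W$. If $\beta=1$, the involution $\psi\mapsto J\bar\psi$ preserves each
eigenspace. In the vertex gauge it reads $x\mapsto W\bar x$. So we may also
require
\begin{equation}\label{eq:real}
\psi_j(Jb)=\overline{\psi_j(b)}\qquad(\beta=1).
\end{equation}
Primes refer to the copy $D'$.

\begin{corollary}\label{co:gauss}
For every $p$, the distance to $\cG$ of the empirical law over $b$ of
\[
\Bigl(\bigl(\psi_j(b),\psi_j'(b)\bigr)_{j\le p},\
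\bigl(\psi_j(Jb),\psi_j'(Jb)\bigr)_{j\le p}\Bigr)
\]
tends to $0$ in probability.
\end{corollary}

\begin{proof}
By the argument for~\eqref{eq:tree}, the eigenvalues of $U$ become
equidistributed, so $\lambda_p/N\to0$ in probability. Hence
Proposition~\ref{pr:gauss} applies to the first $p$ eigenvectors of $W\Sigma_0$
and $W'\Sigma_0$. Up to the factors $e^{i\lambda_j/N}$ and $e^{i\lambda'_j/N}$,
the displayed vector is the image of $u_b$ under the element of $\mathbb T$
with $\vartheta=(D_b,D_b')$ and $\alpha=\bar A_b$. Given $J$ and all the
$\vartheta_b,\alpha_b$, these elements are uniform, and they are independent
for different edges. The law of large numbers and the $\mathbb T$-invariance of
the laws in $\cG$ complete the proof.
\end{proof}

\section{Asymptotic Analysis}
\label{se:asym}

We now freeze the closed graph $(J,A)$. Only $D$, $D'$ and the cuts remain
random. Call a sequence of closed graphs \textit{good} if
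\begin{enumerate}
\item[(a)] the conclusion of Corollary~\ref{co:gauss} holds along it for every $p$;
\item[(b)] for some $C$, we have $\E\|S_O(e^{-m/N})\|^2\le Cm^{-1/4}$ for $n=2$
and all powers of two $m\le N$.
\end{enumerate}
By Proposition~\ref{pr:local}, Corollary~\ref{co:gauss} and Markov's
inequality, for each $\varepsilon>0$ there are sets of closed graphs, of
probability at least $1-\varepsilon$, such that every sequence drawn from them
is good.

It is therefore enough to prove the following statement. \textit{Along a good
sequence, with lengths that are arbitrary functions of the cuts, the objects in
Theorems~\ref{th:S}, \ref{th:process} and~\ref{th:BGS}, built from $D$ and from
$D'$ with the same cuts, converge in law to two independent copies of the
asserted limits.} Indeed, the conditional expectation of a bounded continuous
test function, given the cuts, then has the right limiting mean and a variance
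that tends to zero. Uniformity in the lengths follows by choosing nearly the
worst lengths for each set of cuts. We may pass to subsequences, because the
limit will be identified uniquely.

\subsection{The Reactance Matrix}

Let $g_j\in\C^M$ be the restriction of $\psi_j$ to $O$, and define
\[
K_N(w)=\frac1N\sum_j\cot\Bigl(\frac{\lambda_j-w}{2N}\Bigr)g_jg_j^* .
\]
With $z=e^{iw/N}$, this is the $O\times O$ block of $i(1+zU)(1-zU)^{-1}$.
By~\eqref{eq:wave}, the same block of $(1-zU)^{-1}$ is $(1-zJS_O(z))^{-1}$.
Hence
\begin{equation}\label{eq:cayley}
zJS_O(z)=\frac{K_N(w)-i}{K_N(w)+i}.
\end{equation}
Each entry of $K_N$ involves at most two edges. So (b) gives, for every $n$ and
$\varepsilon>0$,
\begin{equation}\label{eq:far}
\lim_{m\to\infty}\limsup_{N\to\infty}\Prob\bigl(\|K_N(im)-i\|>\varepsilon\bigr)=0 .
\end{equation}
Here and below $m$ runs through the powers of two.

Multiplying $D$ by a phase rotates the spectrum of $U$ and preserves its
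eigenspaces. Therefore the random measures
\begin{equation}\label{eq:intensity}
\sum_j\delta_{\lambda_j}\quad\text{and}\quad\sum_j|\psi_j(b)|^2\delta_{\lambda_j}
\quad\text{are stationary with intensity }\frac1{2\pi}
\end{equation}
on the circle of length $2\pi N$. For bounded $w,w'$, the coefficient of
$g_jg_j^*$ in $K_N(w)-K_N(w')$ and in $\im K_N(w)$ is $O(\lambda_j^{-2})$ for
large $|\lambda_j|$. By~\eqref{eq:intensity}, the tails of these sums are
uniformly small in $L^1$.

Each $\lambda_p$ is tight. To see this, note that the first $p$ terms of a
diagonal entry of $\im K_N(im)$ have mean $O(p/m)$, and the terms with
$|\lambda_j|>R$ have mean $O(m/R)$. If $p\ll m\ll R$, then~\eqref{eq:far} shows
that $|\lambda_p|>R$ is unlikely.

Pass to a subsequence along which the $\lambda_j$, $\lambda_j'$ and the
empirical laws in (a) converge jointly in law. We keep the same symbols for the
limits, and write $X=\{\lambda_j\}$. Given the graph and the phases, the cut
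edges are asymptotically independent samples from the empirical law. So the
$g_j$ converge too, and they are conditionally Gaussian. By~\eqref{eq:far} and
the tail bound, $K_N$ converges jointly with them, locally uniformly in
$\im w>0$, to
\begin{equation}\label{eq:K}
K(w)=\lim_{m\to\infty}\Bigl[\,i+2\sum_j\Bigl(\frac1{\lambda_j-w}
-\frac1{\lambda_j-im}\Bigr)g_jg_j^*\Bigr],
\end{equation}
where the limit is in probability. For the same reasons,
\begin{equation}\label{eq:mass}
\sum_j\frac{2m}{\lambda_j^2+m^2}\,g_jg_j^*\to1\quad\text{in probability as }m\to\infty .
\end{equation}
Thus $K$ is meromorphic, has its poles in $X$, and is Hermitian elsewhere on
the real axis.

Let $\Omega=1$ if $\beta=2$. If $\beta=1$, let $\Omega$ be the direct sum of
$n$ copies of
$2^{-1/2}\left(\begin{smallmatrix}1&i\\1&-i\end{smallmatrix}\right)$.

\begin{lemma}\label{le:marks}
We have $g_j=\Omega\gamma_j$ and $g_j'=\Omega\gamma_j'$, where the
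$\gamma_j,\gamma_j'$ are independent standard Gaussian vectors as
in~\eqref{eq:model}, independent of $X$ and $X'$.
\end{lemma}

\begin{proof}
Let $(c_{jl})$ be the covariance matrix of $(\psi_j(b))_j$ under the limiting
empirical law. By orthogonality and Fatou's lemma, $0\le c\le1$ as matrices.

The limit of the second measure in~\eqref{eq:intensity} is stationary, with
some intensity $c_*/2\pi$. Each diagonal entry in~\eqref{eq:mass} then has mean
$c_*$, so $c_*\ge1$. On the other hand, $c_*/2\pi$ is the intensity of
$\sum_jc_{jj}\delta_{\lambda_j}$, and $X$ has intensity at most $1/2\pi$. Hence
every $c_{jj}$ equals $1$, and so $c=1$. The same holds for $(\psi_j(Jb))_j$,
which has the same empirical law.

Now use the invariance under $\mathbb T$. It shows that $(\psi_j(b))_j$ is
circularly symmetric, and that the primed and unprimed variables are
uncorrelated. If $\beta=2$, it also shows that the values at $b$ and at $Jb$
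are uncorrelated. If $\beta=1$, these values are related by~\eqref{eq:real}.
The limiting Gaussian law is thus deterministic and is the one stated.
\end{proof}

Write $K=\Omega\bK\Omega^*$ and $\bS=(\bK-i)(\bK+i)^{-1}$. We shall see that
this agrees with~\eqref{eq:model}. By~\eqref{eq:cayley}, the function
$S_O(e^{iw/N})$ converges in law to
\begin{equation}\label{eq:limitS}
\mathcal S=J\bS\quad(\beta=2),\qquad
\mathcal S=\bar\Omega\,\bS\,\bar\Omega^T\quad(\beta=1).
\end{equation}
In the second formula we used $J\Omega=\bar\Omega$.

\subsection{The Symmetry Group}

\begin{proposition}\label{pr:group}
For every $B\in\mathrm U(M)$, the random function $\bS$ has the same law as
$B\bS$ if $\beta=2$, and as $B\bS B^T$ if $\beta=1$. Consequently $\mathcal S$
has the law of $\bS$, and $\bS(0)$ is distributed according to the circular
ensemble.
\end{proposition}

\begin{proof}
There are two sources of invariance. By Lemma~\ref{le:marks} and~\eqref{eq:K},
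the law of $\bS$ is invariant under conjugation by $\mathrm U(M)$ if $\beta=2$,
and by $\mathrm O(M)$ if $\beta=1$. Next, multiplying the $D_b$, $b\in O$, by
fixed phases replaces $S_O(z)$ by $\Theta S_O(z)\Theta$, where $\Theta$ is an
arbitrary diagonal unitary matrix. This preserves the law of $D$. Hence
$\Theta\mathcal S\Theta$ has the law of $\mathcal S$. Suppose first that
$M\ge4$.

Let $\beta=2$, and let $\Theta$ be $e^{i\phi}$ on one cut edge and $1$ on the
others. It commutes with $J$, so $\Theta\bS\Theta$ has the law of $\bS$.
Conjugating by $\Theta$, we find that $\Theta^2\bS$ does too. The matrices $B$
for which $B\bS$ has the law of $\bS$ form a closed subgroup of $\mathrm U(M)$.
It is normal, by the invariance under conjugation, and it contains non-scalar
matrices of arbitrary determinant. So it is $\mathrm U(M)$.

Let $\beta=1$. The matrices $B$ for which $B\mathcal SB^T$ has the law of
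$\mathcal S$ form a closed subgroup. It contains the diagonal torus, so its Lie
algebra is the sum of the diagonal and some root spaces. Such a subalgebra is
block diagonal, with full blocks $\mathfrak u(M_i)$. The subgroup also contains
$\bar\Omega\,\mathrm{SO}(M)\,\bar\Omega^{-1}$, which is connected and acts
irreducibly on $\C^M$. Hence there is only one block.

If $M=2$, use $(1-\bS)^{-1}=(\bK+i)/2i$. It shows that $\bS$ is the Schur
complement $\bS_{11}+\bS_{12}(1-\bS_{22})^{-1}\bS_{21}$ of the corresponding
function for $M=4$, from which it inherits the invariance.

Finally, $0\notin X$ almost surely, because $X$ has bounded intensity. Thus
$\bS(0)$ is unitary, and it is symmetric if $\beta=1$. The invariance just
proved characterizes the CUE and the COE.
\end{proof}

\subsection{Identification of the Levels}

\begin{proposition}\label{pr:sine}
The process $X$ is $\Sine_\beta$, and $\bK$ is given by~\eqref{eq:model}.
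\end{proposition}

\begin{proof}
The law of $X$ does not depend on $M$, and $\sum_j\lambda_j^{-2}<\infty$ almost
surely. Given $X$, the series $\sum_j(\gamma_j\gamma_j^*-1)/(\lambda_j-im)$
converges in $L^2$ and tends to $0$ as $m\to\infty$. Hence~\eqref{eq:K} gives
\[
\bK(0)=c(X)+2\sum_j\frac{\gamma_j\gamma_j^*-1}{\lambda_j},
\]
with a finite scalar $c(X)$ that does not depend on $M$.

Divide by $M$. Given $X$, the terms with $j>p$ have a mean square
Hilbert--Schmidt norm at most $C\sum_{j>p}\lambda_j^{-2}$, uniformly in $M$.
The other terms differ from $\sum_{j\le p}2\gamma_j\gamma_j^*/(M\lambda_j)$ by
a scalar of order $1/M$. The vectors $\gamma_j/\sqrt M$, $j\le p$, become
orthonormal as $M\to\infty$. By Weyl's inequalities, outside any neighbourhood
of $0$ the eigenvalues of $\bK(0)/M$ converge in probability to the points
$2/\lambda_j$.

An eigenvalue $\cot(\phi/2)$ of $\bK(0)$ corresponds to the eigenvalue
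$e^{-i\phi}$ of $\bS(0)$. So the points $M\phi$ converge to $X$. By
Proposition~\ref{pr:group}, they also converge in law to $\Sine_\beta$.

Since the counting function of $\Sine_\beta$ has logarithmic variance,
summation by parts shows that
$\lim_R\sum_{|\lambda_j|\le R}2/(\lambda_j-im)$ exists and tends to $i$ in
probability as $m\to\infty$. Thus~\eqref{eq:K} reduces to~\eqref{eq:model}.
\end{proof}

The spectra $X$ and $X'$ are independent, because they are so for every $N$. By
Lemma~\ref{le:marks}, the limits $\mathcal S$ and $\mathcal S'$ are independent
as well.

\subsection{Unequal Lengths}

A shift of $k$ does not change the phases of all edges by the same amount. We
show that the difference is negligible. Let $\Pi$ be the orthogonal projection
onto the span of $\psi_1,\dots,\psi_p$.

\begin{lemma}\label{le:que}
We have $\|\Pi F\Pi\|\to0$ in probability, uniformly over deterministic
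diagonal matrices $F$ with $\|F\|\le1$ and $\trace F=0$.
\end{lemma}

\begin{proof}
The entries are $N^{-1}\sum_bF_b\bigl(\overline{\psi_j(b)}\psi_l(b)-\delta_{jl}\bigr)$.
By Lemma~\ref{le:marks} the second moments converge to those of the Gaussian
limit, so the summands are uniformly integrable. We may therefore replace the
bracket by a bounded continuous function $\phi_b$ of $(\psi_j(b))_{j\le p}$
whose Gaussian mean is zero. By the Cauchy--Schwarz inequality,
\[
\Bigl(\E\Bigl|\frac1N\sum_bF_b\phi_b\Bigr|^2\Bigr)^2
\le\frac1{N^2}\sum_{b,c}\bigl|\E\,\phi_b\bar\phi_c\bigr|^2
=\E\Bigl|\frac1N\sum_b\phi_b\overline{\phi_b'}\Bigr|^2 .
\]
The right-hand side tends to $0$, since the two copies are independent under
the limiting empirical law.
\end{proof}

Write $S_N(w)=S(k+w/2\cL)$. It is obtained by multiplying each $D_b$ by
$e^{iw\ell_b/2\cL}$.

\begin{lemma}\label{le:lengths}
If $\im w>0$, then $S_N(w)-S_O(e^{iw/N})\to0$ in probability.
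\end{lemma}

\begin{proof}
Put $1+F_b=N(\ell_b+\ell_{Jb})/2\cL$, so that $\trace F=0$ and
$-\frac12\le F_b\le1$. This matrix depends on the cuts but not on $D$. Let
$Z_s=\exp\bigl(iw(1+sF)/N\bigr)$, and let $S[s]$ be the scattering matrix
obtained by replacing $z$ in~\eqref{eq:wave} with the entries of $Z_s$. Then
$S[0]=S_O(z)$ with $z=e^{iw/N}$, and $S[1]=S_N(w)+O(1/N)$.

In a complex neighbourhood of $[0,1]$ that does not depend on $N$, the function
$S[s]$ is holomorphic and contractive. By Vitali's theorem it is enough to show
that $S[s]-S[0]\to0$ for small $s$. As in~\eqref{eq:cayley}, this follows if
the $O\times O$ block of $(1-Z_sU)^{-1}-(1-zU)^{-1}$ tends to $0$.

Put $R=(1-zU)^{-1}$, $\tilde R=zUR$ and
$\Phi=Z_s/z-1=iswF/N+O(N^{-2})$. Since $\|R\|=O(N)$, we have
$\|\Phi\tilde R\|\le\frac12$ for small $s$. The $(b,c)$ entry of the difference
is then
\[
\langle R^*e_b,\Phi\tilde Rv\rangle,\qquad v=(1-\Phi\tilde R)^{-1}e_c .
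\]
By~\eqref{eq:intensity}, the vectors $R^*e_b$ and $\tilde Re_c$ have norms of
order $N^{1/2}$ in probability. Hence $\|v-e_c\|$ is of order $N^{-1/2}$, and
$\|\tilde Rv\|$ is of order $N^{1/2}$.

Now use the tail bound from~\eqref{eq:intensity} and
$\|(1-\Pi)\tilde R\|=O(N/|\lambda_p|)$. They show that the components of
$R^*e_b$ and $\tilde Rv$ orthogonal to the range of $\Pi$ are an arbitrarily
small multiple of $N^{1/2}$, with high probability, when $p$ is large. Since
$\|\Phi\|=O(1/N)$, their contribution is small. The remaining term is of order
$N\|\Pi\Phi\Pi\|$, which tends to $0$ by Lemma~\ref{le:que}.
\end{proof}

\subsection{Real Energies}

By Lemma~\ref{le:lengths} and Montel's theorem, $S_N$ converges in law to
$\mathcal S$, locally uniformly in the upper half-plane. Hence
\[
\hat K_N=i(1+JS_N)(1-JS_N)^{-1}
\]
converges there to $K$. Each $\hat K_N$ is a meromorphic Herglotz function,
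Hermitian on the real axis. Its poles belong to the rescaled spectrum
$X_N=\{2\cL(k_j-k)\}$ of the closed graph.

The process $X_N$ is stationary and, by Weyl's law, has intensity $1/2\pi$.
Pass to a subsequence along which it converges jointly with the other objects
to a process $\hat X$, and realize the convergence almost surely. Every point
of $X$ is a pole of $K$, and so it is a limit of poles of $\hat K_N$. Thus
$\hat X\supset X$. But $X$ is simple with intensity $1/2\pi$, and the intensity
of $\hat X$ is at most $1/2\pi$. Therefore $\hat X=X$. Together with
Proposition~\ref{pr:sine}, this proves Theorem~\ref{th:BGS}.

Almost surely, some interval around $0$ contains no point of $X_N$ for all
large $N$. By the Nevanlinna representation, $\hat K_N\to K$ uniformly on a
complex neighbourhood of $0$. So $S_N(0)$ and $S_N'(0)$ converge to
$\mathcal S(0)$ and $\mathcal S'(0)$. By Proposition~\ref{pr:group}, this
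proves Theorems~\ref{th:S} and~\ref{th:process}. All the limits hold jointly
for $D$ and $D'$, and the two copies are independent, as required at the start
of this section. \qed

\section{Conclusions and Open Problems}

We have shown that a typical large regular quantum graph without
backscattering, observed over a long range of wave numbers, has the statistics
predicted by RMT for $\beta=1,2$. This holds for the scattering matrix with a
fixed number of channels, for its dependence on the energy, and for the
spectrum. The distributions of the conductance, shot noise and Wigner delay
time that are computed from the circular, Jacobi and Laguerre Ensembles
therefore describe individual deterministic systems.

Several questions remain. The graphs are typical rather than explicit. The
randomness of the graph and of the magnetic phases is used only to verify
conditions (a) and (b) of Sec.~\ref{se:asym}, and it would be interesting to
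verify them for an explicit family of expanders. Vertex conditions with
backscattering, such as those of Kirchhoff, are not covered, because the
reflection amplitude of the infinite tree is then a non-trivial random
variable. We have not treated $\beta=4$ or the superconducting classes.

The entropy argument gives no rate of convergence. Consequently the number of
channels can grow with $V$ only at an unspecified slow rate. For the delay
time, which is unbounded, we obtain convergence in distribution but not
convergence of the moments. For chaotic billiards, the circular ensemble
hypothesis remains open.

\appendix

\section{Proof of Lemma~\ref{le:entropy}}
\label{ap:entropy}

The inequality $\Delta\ge0$ below is the entropic form of the geometric
Brascamp--Lieb inequality. Its proof by heat flow and its cases of equality are
treated in~\cite{CC09,Val08}, and a version of it is used in~\cite{BS19}. We
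give the short argument needed here.

For $t>0$ put
\[
\Delta(t)=\frac12\sum_{a=1}^dh(\pi_a\mu_t)-h(\mu_t).
\]
The entropy is strictly concave, and it is invariant under
$\mathbb T\cup\iota\mathbb T$. Hence
\begin{equation}\label{eq:concave}
d\,H(\mu)\ge\Delta(1),
\end{equation}
with equality only if every $\pi_a\mu_1$ has density $f$.

Let $\varrho_t$ be the density of $\mu_t$, which is smooth and positive, and
let $\mathcal I$ denote the Fisher information. By~\eqref{eq:frame},
$\pi_a\mu_t$ also evolves by the heat flow. De Bruijn's identity gives
\[
2\Delta'(t)=\frac12\sum_a\mathcal I(\pi_a\mu_t)-\mathcal I(\mu_t).
\]
If $\xi$ has law $\mu_t$, the score of $\pi_a\mu_t$ is the conditional
expectation of $\pi_a\nabla\log\varrho_t(\xi)$ given $\pi_a\xi$. Therefore
\[
\sum_a\mathcal I(\pi_a\mu_t)\le\sum_a\E|\pi_a\nabla\log\varrho_t|^2
=2\,\mathcal I(\mu_t),
\]
and $\Delta$ is non-increasing. Comparison with Gaussian laws shows that
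$\Delta(t)\to0$ as $t\to\infty$. Thus $\Delta\ge0$ and $H(\mu)\ge0$.

Suppose that $H(\mu)=0$. Then $\Delta$ vanishes on $[1,\infty)$. So for $t=2$
and each $a$, the vector $\pi_a\nabla\log\varrho_t(\xi)$ depends only on
$\pi_a\xi$. This means that the Hessian of $\log\varrho_t$ commutes everywhere
with the projections $P_a=\pi_a^T\pi_a$.

Let $\mathcal T$ be the third derivative of $\log\varrho_t$ at some point. It
is a symmetric trilinear form, and each $P_a$ can be moved from any one of its
arguments to any other. Hence
\[
\mathcal T(P_aP_c\xi,\eta,\zeta)=\mathcal T(\xi,P_a\eta,P_c\zeta)
=\mathcal T(P_cP_a\xi,\eta,\zeta).
\]
The kernel of $\mathcal T$ is thus invariant under the $P_a$ and contains the
ranges of their commutators. On its orthogonal complement the $P_a$ commute.

If this complement is not zero, it contains a common eigenvector of the $P_a$.
Since $\sum_aP_a=2$, the eigenvector is fixed by exactly two projections, $P_a$
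and $P_c$, and is annihilated by the others. The projections act separately on
each complex coordinate of $\cE$, so there is a non-zero $\xi\in\C^d$ with the
same property. It is supported on $\{a,c\}$, and it is a linear combination of
$e_a$ and $\sigma^*e_a$. By~\eqref{eq:sigma}, $\sigma^*e_a$ is not supported on
$\{a,c\}$. Hence $\xi$ is a multiple of $e_a$. By symmetry it is also a
multiple of $e_c$, which is a contradiction.

Therefore $\mathcal T=0$ everywhere. So $\mu_2$ is Gaussian, and hence so is
$\mu$. Equality in~\eqref{eq:concave} shows that the laws $\pi_a\mu_1$ coincide
and are $\mathbb T$-invariant. The same then holds for the $\pi_a\mu$. They are
centred because $-1\in\mathbb T$. Thus $\bar\mu\in\cG$. \qed

\end{document}
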